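\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Hy}{\mathbf H^2}
\newcommand{\rd}{\mathrm d}
\newcommand{\fe}{\mathfrak e}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Periodic arrays of rotating black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct rotating analogues of the periodic Schwarzschild solution of Myers and Korotkin--Nicolai, and classify them under a growth condition.
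If the angular momentum per period is non-zero, then they exist if and only if the horizons occupy less than half of the axis.
Moreover, any finite list of horizons satisfying this bound can be arranged periodically so that the spacetime has no conical singularities.
The proof combines Weinstein's harmonic map formulation with a slicewise a priori estimate modelled on the work of S\'a Earp and Jacob--Walpuski on Hermitian Yang--Mills metrics over cylindrical ends.
\end{abstract}

{\small\noindent
\textbf{Keywords:} \textit{stationary vacuum spacetimes, periodic black holes, singular harmonic maps}\\
\textbf{MSC2020:} 83C57; 58E20, 53C07}

\section{Introduction}

The subject of this paper is stationary, axisymmetric vacuum spacetimes of dimension four which contain an infinite periodic row of rotating black holes.

For finitely many black holes and an asymptotically flat end there is a well-developed theory.
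Weinstein \cite{W90,W92,W96} solved the reduced Einstein equations for arbitrary masses, angular momenta and positions.
His spacetimes may have conical singularities along the axis, which act as struts between the horizons.
These are expected to be unavoidable, and this has been confirmed in several cases \cite{LT91,NH}.

In a periodic row the forces can cancel.
Myers \cite{My} and Korotkin and Nicolai \cite{KN1} found a static example by superposing infinitely many Schwarzschild potentials; see \cite{KWY} for further static solutions.
Since \cite{KN1,KN2} it has been an open problem whether there is a periodic analogue of the \emph{Kerr} solution.
Here the equations are non-linear and superposition is not available.
Peraza, Reiris and Ortiz \cite{PRO} found such solutions numerically when the horizons are far enough apart, and observed that they are asymptotic to the rotating cylinders of Lewis and van Stockum \cite{Le,vS}.
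Korotkin and Peraza \cite{KP} studied them as limits of multi-soliton solutions.
Peraza and Reiris \cite{PR} proved that rotation is impossible when the horizons are too close together.
To our knowledge, existence has not been proved for any choice of parameters.

\paragraph{Main results}

We look for metrics of the form
\begin{equation}\label{Eq_Metric}
  g=-\frac{\rho^2}{X}\,\rd t^2+X(\rd\phi-\Omega\,\rd t)^2+\frac{e^{2\gamma}}{X}(\rd\rho^2+\rd z^2),
\end{equation}
whose coefficients depend on $\rho$ and $z$ only and have period one in $z$.
(Any other period can be reduced to this by rescaling the coordinates.)
The vacuum equations say that $X$ and the twist potential $Y$ define a harmonic map $\Phi=(X,Y)$ into the hyperbolic plane.

The boundary data form a \emph{periodic rod structure}.
Each period of the $z$--axis is divided alternately into horizon rods of lengths $h_1,\ldots,h_N>0$ and axis rods of lengths $a_1,\ldots,a_N>0$.
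The $j$--th horizon carries an angular momentum $J_j\in\R$.
On the $j$--th axis rod $Y$ takes a constant value $y_j$, and $y_j-y_{j-1}=8J_j$.
Set
\[
  h:=\sum_{j=1}^N h_j,\qquad J:=\sum_{j=1}^N J_j,\qquad b_0:=2(1-h),\qquad
  \alpha:=\max_{y\in\R}\sum_{1\le j\le N,\ y_j=y}a_j .
\]
We call a harmonic map with these boundary data a \emph{solution}; see Definition~\ref{Def_Solution}.
It is \emph{tame} if there is a $k$ such that $X\ge\rho^{-k}$ for all large $\rho$.

\begin{theorem}\label{Thm_Main}
Fix a periodic rod structure in which not all $J_j$ vanish.
For every tame solution the exponent
\[
  b:=\lim_{\rho\to\infty}\frac{\log X}{\log\rho}
\]
exists, uniformly in $z$, and the following hold.
\begin{enumerate}
\item If $J\ne0$, then the exponent is a bijection from the set of tame solutions to $[1,b_0)$.
In particular, a tame solution exists if and only if $h<1/2$.
\item If $J=0$, then the exponent is a bijection from the set of tame solutions with $b>0$ to $(\max\{0,4\alpha-b_0\},b_0)$.
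\end{enumerate}
As $\rho\to\infty$, these solutions satisfy $X\asymp\rho^b$, except that $X\asymp\rho\log\rho$ if $J\ne0$ and $b=1$.
\end{theorem}

We call \eqref{Eq_Metric} a \emph{regular periodic spacetime} if it is a periodic vacuum metric with the following three properties.
It extends smoothly across the axis rods.
It extends smoothly to a non-degenerate bifurcate Killing horizon with spherical cross-section at each horizon rod.
The hypersurfaces $\{t=\mathrm{const}\}$ are complete as manifolds with boundary.

\begin{theorem}\label{Thm_Balance}
Let $h_1,\ldots,h_N>0$ and $J_1,\ldots,J_N\in\R$ satisfy $h<1/2$ and $J\neq0$, and let $b\in[1,b_0)$.
There are $a_1,\ldots,a_N>0$ with sum $1-h$ such that the solution with exponent $b$ defines a regular periodic spacetime.
\end{theorem}

\begin{remark}
The discovery that rotation forces an upper bound on $h$ is due to \cite{PR}, under hypotheses different from ours.
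Theorem~\ref{Thm_Main} adds existence, uniqueness and the sharpness of the bound.
\end{remark}

\begin{remark}
Some growth condition is needed for uniqueness.
Already in the static case one can add the harmonic function $I_0(2\pi\rho)\cos 2\pi z$ to $\log X$.
We do not treat degenerate horizons, or the case $J=0$, $b\le0$.
We also make no claim that the positions in Theorem~\ref{Thm_Balance} are unique.
\end{remark}

\paragraph{Examples and applications}

For $N=1$ there are no positions to choose, and we obtain the periodic Kerr solutions.
Proposition~\ref{Prop_Smarr} expresses $b$ in terms of the angular velocity $\Omega_1$ of the horizon.
The result is that there is a tame periodic Kerr solution with parameters $h$, $J\ne0$ and $\Omega_1$ if and only if
\[
  0<8J\Omega_1\le 1-2h .
\]
It is unique, and it is a regular periodic spacetime.

For $N\ge2$, Theorem~\ref{Thm_Balance} gives equilibria without any symmetry, in which the horizons have different sizes and may spin in opposite directions.

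Finally, take $N=2$, $h_1=h_2$, $a_1=a_2$ and $J_1=-J_2\neq0$.
Then $4\alpha=b_0$, so every $h\in(0,1)$ and $b\in(0,b_0)$ occur.
These counter-rotating arrays are regular as well; see Corollary~\ref{Cor_Counter}.

\paragraph{Proof idea}

Following Weinstein \cite{W96}, we choose a model map $\Phi_0$ and solve Dirichlet problems on an exhaustion.
The task is to bound $d(\Phi,\Phi_0)$.
In $\R^3$ this is done with a decaying solution of $\Delta f=-|\tau(\Phi_0)|$, where $\tau$ is the tension field.
On $\R^2\times S^1$ no such barrier exists, because solutions of this equation decrease linearly in $\log\rho$.

The same obstacle arises for Hermitian Yang--Mills metrics over asymptotically cylindrical K\"ahler manifolds.
Jacob and Walpuski \cite{JW}, building on S\'a Earp \cite{SE}, overcome it by playing a global energy bound against the coercivity of a functional on the compact transverse slices, and by using the maximum principle to pass between the slices and the rest of the manifold.
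We follow this scheme.
Our slices are the circles $\{\rho=\mathrm{const}\}$, around which $Y$ increases by $8J$.
This monodromy is unipotent, so the slices are only semistable: they prevent $X$ from being small, but not from being large.
The second alternative is excluded by $b<b_0$, much as in the equation of Kazdan and Warner \cite{KW}.

The estimate remains uniform as axis rods shrink to points.
This allows us to remove the struts with Brouwer's fixed point theorem.
The idea of removing cone angles by a continuity argument in the rod lengths appears in the work of Li and Sun \cite{LS} on gravitational instantons.

\paragraph{Conventions}

The letter $c$ stands for a positive constant, not necessarily the same at each appearance.
It may depend on the rod structure and on $b$, but never on the domain of a Dirichlet problem.
The notation $x\lesssim y$ means $x\le cy$, and $x\asymp y$ means $x\lesssim y\lesssim x$.

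\section{Periodic rod structures}

This section fixes notation and collects the standard facts we need.

Let $(\rho,\phi,z)$ be cylindrical coordinates on $\R^3$, and set $\ell:=\log\rho$.
All functions and maps are independent of $\phi$.
The operators $\nabla$, $\dv$ and $\Delta=\partial_\rho^2+\rho^{-1}\partial_\rho+\partial_z^2$ are the Euclidean ones.
Let $W$ be the quotient of $\R^3$ by $z\mapsto z+1$.
For a function $f$ on $W$ we write
\[
  \bar f(\rho):=\int_0^1f(\rho,z)\,\rd z\quad\text{and}\quad\int f:=\int_0^\infty\bar f(\rho)\,\rho\,\rd\rho .
\]

\subsection{The reduced equations}

Equip $\Hy=\{(X,Y):X>0\}$ with the metric $X^{-2}(\rd X^2+\rd Y^2)$.
Its distance function is given by
\begin{equation}\label{Eq_Distance}
  \cosh d\big((X,Y),(X',Y')\big)=1+\frac{(X-X')^2+(Y-Y')^2}{2XX'} .
\end{equation}
Given $\Phi=(X,Y)$, set $u:=\log X$ and $\fe:=X^{-2}|\nabla Y|^2$.
Thus $|\rd\Phi|^2=|\nabla u|^2+\fe$, and $\Phi$ is harmonic if and only if
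\begin{equation}\label{Eq_Harmonic}
  \Delta u=-\fe\quad\text{and}\quad\dv(X^{-2}\nabla Y)=0 .
\end{equation}
If this holds, then the right-hand sides of
\begin{equation}\label{Eq_Quadrature}
\begin{split}
  \rd\Omega&=\rho X^{-2}(Y_\rho\,\rd z-Y_z\,\rd\rho),\\
  \rd\gamma&=\frac\rho4\big(|\Phi_\rho|^2-|\Phi_z|^2\big)\rd\rho+\frac\rho2\langle\Phi_\rho,\Phi_z\rangle\,\rd z
\end{split}
\end{equation}
are closed on the half-plane $\rho>0$, and \eqref{Eq_Metric} solves the vacuum equations; see \cite{W90}.
Differentiating once more gives
\begin{equation}\label{Eq_Gamma}
  \gamma_{\rho\rho}+\gamma_{zz}=-\tfrac14|\rd\Phi|^2 .
\end{equation}

\subsection{Boundary conditions}

Extend $h_j$, $a_j$ and $J_j$ periodically to $j\in\Z$, and normalise $y_0=0$.
Denote the horizon rods by $H_j=[p_j,q_j]$ and the axis rods by $A_j=(q_j,p_{j+1})$, with $p_1=0$.
The points $p_j$ and $q_j$ are called \emph{poles}.
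Let $\Gamma$ be the union of the closures $\bar A_j$, viewed as a subset of the $z$--axis or of $W$.

The Schwarzschild solution with horizon $H_j$ has $Y=0$ and $X=e^{U_j}$, where
\[
  U_j:=2\log\rho+\int_{H_j}\frac{\rd\zeta}{\sqrt{\rho^2+(z-\zeta)^2}} .
\]
The static periodic solution has $Y=0$ and $X=e^U$, where
\begin{equation}\label{Eq_U}
  U:=2\log\rho+\sum_{j\in\Z}\int_{H_j}\bigg(\frac1{\sqrt{\rho^2+(z-\zeta)^2}}-\frac1{1+|\zeta|}\bigg)\rd\zeta .
\end{equation}
The function $U$ is smooth and harmonic on $W\setminus\Gamma$, and $\bar U=b_0\ell+\mathrm{const}$.
Near $A_j$, the difference $U-2\log\rho$ is smooth.
Near a pole $p$ we use coordinates $r_1,r_2\ge0$ defined by
\begin{equation}\label{Eq_Pole}
  \rho=2r_1r_2\quad\text{and}\quad z-p=\pm(r_1^2-r_2^2),
\end{equation}
with the sign chosen so that the axis rod is $\{r_2=0\}$.
There $U-2\log r_2$ is a smooth function on $\R^3$.

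\begin{definition}\label{Def_Solution}
A \textbf{solution} is a smooth harmonic map $\Phi=(X,Y)\colon\R^3\setminus\Gamma\to\Hy$ such that
\begin{equation}\label{Eq_Equivariance}
  X(\rho,z+1)=X(\rho,z),\qquad Y(\rho,z+1)=Y(\rho,z)+8J,
\end{equation}
and such that $u-U$ and $(Y-y_j)/X$ are bounded near $\bar A_j$ for every $j$.
\end{definition}

These are Weinstein's boundary conditions.
The maps $(X,Y)\mapsto(X,Y+8J)$ are isometries, so $|\rd\Phi|$, $\fe$ and the distance between two maps satisfying \eqref{Eq_Equivariance} descend to $W$.

\subsection{Harmonic maps into the hyperbolic plane}

We use the following classical results for maps from flat domains to $\Hy$.

\begin{prop}\label{Prop_Facts}\
\begin{enumerate}
\item {\rm(Schoen and Yau \cite{SY})} In the weak sense, $\Delta d(\Phi,\Psi)\ge-|\tau(\Phi)|-|\tau(\Psi)|$.
If $\Phi$ and $\Psi$ are harmonic on a connected domain and $d(\Phi,\Psi)$ is a positive constant, then $\Phi$ takes values in a geodesic.
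\item {\rm(Eells and Sampson \cite{ES}, Cheng \cite{Ch})} If $\Phi$ is harmonic, then $|\rd\Phi|^2$ is subharmonic.
A locally uniformly bounded sequence of harmonic maps has a subsequence which converges in $C^\infty_{\rm loc}$.
\item {\rm(Hamilton \cite{Ha}; see \cite{Do} for the twisted case)} Let $D\subset W$ be a compact domain with smooth boundary.
For given smooth boundary values there is a unique harmonic map on $D$ satisfying \eqref{Eq_Equivariance}.
It minimises the energy among all such maps with these boundary values.
\end{enumerate}
\end{prop}

\section{The exhaustion method}\label{Sec_Exhaustion}

In this section we reduce the existence part of Theorem~\ref{Thm_Main} to an a priori estimate.
Fix $b$ in the interval specified there.

For $\rho>1$ set
\[
  X_\infty:=\begin{cases}
  8|J|\,\rho\,\dfrac{\sinh(\nu\ell)}{\nu}&\text{if }J\ne0,\text{ with }\nu:=b-1,\\[2mm]
  \rho^b&\text{if }J=0 .
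  \end{cases}
\]
For $\nu=0$ the fraction is to be read as $\ell$.
A direct computation shows that $(X_\infty,8Jz)$ solves \eqref{Eq_Harmonic}.
For $J\ne0$ this is the solution of Lewis and van Stockum.

Fix a smooth function $\chi\colon\R\to[0,1]$ which is zero on $(-\infty,1/4]$ and one on $[3/4,\infty)$.
Let $\psi(z)$ be equal to $y_j$ on $A_j$ and to $y_{j-1}+8J_j\chi((z-p_j)/h_j)$ on $H_j$.
With $\chi_0:=\chi(\rho-2)$, define the model map $\Phi_0=(X_0,Y_0)$ by
\[
  u_0=\log X_0:=(1-\chi_0)U+\chi_0\log X_\infty\quad\text{and}\quad Y_0:=(1-\chi_0)\psi+8J\chi_0z .
\]
Set $\fe_0:=X_0^{-2}|\nabla Y_0|^2$ and $\sigma:=-\Delta u_0$ on $W\setminus\Gamma$.

\begin{prop}\label{Prop_Model}
With constants independent of $a_1,\ldots,a_N$, the following hold.
\begin{enumerate}
\item The tension $\tau(\Phi_0)$ vanishes for $\rho\ge3$, $|\tau(\Phi_0)|\le c$, and $\int\fe_0\le c$.
\item The function $\sigma$ vanishes for $\rho\le2$ and satisfies $|\sigma|\le c$.
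For $\rho\ge3$ it depends only on $\rho$, and $0\le\sigma\le(\rho\ell)^{-2}$.
\item $\int\sigma=b_0-b>0$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\rho\le2$ the map $\Phi_0$ is harmonic, with $\fe_0=0$, except where $\psi'\ne0$.
This set and the region $2\le\rho\le3$ have distance at least $\min_jh_j/4$ from $\Gamma$.
Therefore, $U$ and its derivatives are uniformly bounded on them.
For $\rho\ge3$ we have $\sigma=\fe_0$, which equals $\nu^2(\rho\sinh\nu\ell)^{-2}$ if $J\ne0$ and vanishes otherwise.
Finally, $\partial_\ell\bar u_0$ equals $b_0$ at $\rho=2$ and tends to $b$ at infinity.
\end{proof}

Let $D\subset W\setminus\Gamma$ be a compact, rotationally symmetric domain with smooth boundary which contains $\{1\le\rho\le4\}$.
Denote by $\Phi_D$ the map which is harmonic in $D$ and agrees with $\Phi_0$ outside the interior of $D$.
By uniqueness it is independent of $\phi$.

\begin{prop}\label{Prop_APriori}
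The map $\Phi=\Phi_D$ and the function $w:=u-u_0$ satisfy
\begin{equation}\label{Eq_APriori}
  d(\Phi,\Phi_0)\le c\quad\text{and}\quad\int|\nabla w|^2+\int\fe\le c .
\end{equation}
If $J\ne0$, then $c$ is independent of $a_1,\ldots,a_N$.
\end{prop}

Granting this, let $D$ run through an exhaustion of $W\setminus\Gamma$.
By Proposition~\ref{Prop_Facts}(2) a subsequence converges to a harmonic map $\Phi_b$, which still satisfies \eqref{Eq_APriori}.
By \eqref{Eq_Distance}, $\Phi_b$ is a solution and $X\asymp X_\infty$ for large $\rho$.
In particular, it is tame and has exponent $b$.

\section{A priori estimate}

\begin{proof}[Proof of Proposition~\ref{Prop_APriori}]
The function $w$ is Lipschitz and supported in $D$.
Set
\[
  E:=\int|\nabla w|^2,\qquad T:=\int\fe\qquad\text{and}\qquad m:=\bar w(3).
\]

\setcounter{step}{0}
\begin{step}\label{Step_Energy}
We have $E+T+2(b_0-b)m\le c(1+\sqrt E)$.
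\end{step}

The energy of $\Phi$ over $D$ is at most that of $\Phi_0$.
Since $w$ vanishes on $\partial D$, integration by parts turns this into
\[
  E+2\int\sigma w+T\le\int\fe_0\le c .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{Eq_Average}
  |\bar w(\rho)-m|\le\sqrt E\,|\log(\rho/3)|^{1/2}.
\end{equation}
Together with the Poincar\'e inequality on the slices over $2\le\rho\le3$ and Proposition~\ref{Prop_Model}(2), this gives
\[
  \Big|\int\sigma(w-m)\Big|\lesssim\sqrt E\,\Big(1+\int_{\log3}^\infty\ell^{-3/2}\,\rd\ell\Big)\lesssim\sqrt E .
\]
The assertion follows from Proposition~\ref{Prop_Model}(3).

\begin{step}\label{Step_Slice}
There is a $\rho_*\in[3,4]$ such that on the slice $\rho=\rho_*$ we have
\[
  |w-m|\le c\sqrt E\quad\text{and}\quad\int_0^1|Y_z|\,\rd z\le c\,e^{m+c\sqrt E}\sqrt T .
\]
\end{step}

Since $\int_3^4\rho\,\rd\rho>2$, we can choose $\rho_*$ such that $\int_0^1w_z^2\,\rd z\le E$ and $\bar\fe(\rho_*)\le T$.
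The first assertion follows from \eqref{Eq_Average}.
The second follows from the first and $|Y_z|\le X_0e^w\sqrt{\fe}$.

\begin{step}\label{Step_Coercive}
There is a constant $\vartheta<1$ such that $-2(b_0-b)m\le\vartheta(E+T)+c$.
\end{step}

Suppose that $J\ne0$.
Then $\int_0^1|Y_z|\,\rd z\ge8|J|$ on every slice, so Step~\ref{Step_Slice} yields
\[
  -m\le c+c\sqrt E+\tfrac12\log T .
\]
This implies the assertion with $\vartheta=1/2$.

Suppose that $J=0$.
Let $\eta$ be the smallest distance between two distinct values of the $y_j$.
If $\int_0^1|Y_z|\,\rd z\ge\eta/4$ on the slice $\rho=\rho_*$, then the previous argument applies.
Otherwise, at most one of these values is within $\eta/4$ of the range of $Y$ on the slice.
Hence the axis rods $A_j$ for which $|Y-y_j|\ge\eta/4$ on the slice have total length at least $1-h-\alpha$ per period.

The inequality $b>4\alpha-b_0$ allows us to fix $\epsilon>0$ with
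\begin{equation}\label{Eq_Epsilon}
  b_0-b<4(1-h-\alpha-\epsilon).
\end{equation}
Shrink the axis rods to fixed compact subintervals, losing a total length of at most $\epsilon$ per period.
Over these subintervals $X_0\le c_1\rho^2$ for $\rho\le4$.
Let $z$ lie in the subinterval of a rod $A_j$ as above.
Along the segment $(0,\rho_*]\times\{z\}$ set
\[
  X':=c_1\rho^2e^w\ge X\quad\text{and}\quad\beta:=\log\frac{X'^2+(Y-y_j)^2}{X'} .
\]
Thus $\beta$ is a Busemann function evaluated at $(X',Y)$.
Busemann functions are $1$--Lipschitz; hence,
\[
  4\beta_\ell-4\le\beta_\ell^2\le(2+w_\ell)^2+\rho^2\fe ,
\]
that is, $4\partial_\ell(\beta-2\ell-w)\le w_\ell^2+\rho^2\fe$.
For small $\rho$ we have $\Phi=\Phi_0$ and thus $\beta-2\ell-w=\log c_1$.
At $\rho_*$ we have $\beta\ge-w-c$.
Therefore,
\[
  \int_0^{\rho_*}(w_\rho^2+\fe)\,\rho\,\rd\rho\ge-8w(\rho_*,z)-c\ge-8m-c\sqrt E-c .
\]
Integrating over a set of such $z$ of measure $1-h-\alpha-\epsilon$ gives
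\[
  -8(1-h-\alpha-\epsilon)m\le E+T+c\sqrt E+c .
\]
The assertion follows from \eqref{Eq_Epsilon}.

\begin{step}\label{Step_OnSlice}
We have $E+T+|m|\le c$, and $d(\Phi,\Phi_0)\le c$ on the slice $\rho=\rho_*$.
\end{step}

Steps~\ref{Step_Energy} and \ref{Step_Coercive} together bound $E+T$.
After that, the former bounds $m$ from above and the latter bounds it from below.
By Step~\ref{Step_Slice}, $w$ and the oscillation of $Y-Y_0$ are bounded on the slice.
It remains to bound $Y$ at a single point of it.

Let $A_j$ be the longest of $A_1,\ldots,A_N$, so that $a_j\ge(1-h)/N$.
Over its middle third, $X_0\lesssim\rho^2$ for $\rho\le4$.
There is a $z$ in this middle third with
\[
  \int_0^4(w_\rho^2+\fe)\,\rho\,\rd\rho\le c .
\]
For this $z$ and $\rho\le\rho_*$ we have $w\le c+c(\log(\rho_*/\rho))^{1/2}$ and, therefore, $X\lesssim\rho$.
Since $Y=y_j$ for small $\rho$,
\[
  |Y(\rho_*,z)-y_j|^2\le\int_0^{\rho_*}\fe\,\rho\,\rd\rho\cdot\int_0^{\rho_*}X^2\,\frac{\rd\rho}\rho\le c .
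\]

\begin{step}
We have $d(\Phi,\Phi_0)\le c$ everywhere.
\end{step}

The function $d:=d(\Phi,\Phi_0)$ vanishes outside the interior of $D$, and $\Delta d\ge-|\tau(\Phi_0)|$ in $D$.
By Proposition~\ref{Prop_Model}(1), $d$ is subharmonic on $D\cap\{\rho\ge\rho_*\}$, and $d+c\rho^2$ is subharmonic on $D\cap\{\rho\le\rho_*\}$.
The maximum principle and Step~\ref{Step_OnSlice} give the assertion.

If $J\ne0$, then the lengths $a_j$ entered only through Proposition~\ref{Prop_Model} and the lower bound for the longest rod.
Consequently, all the constants are independent of them.
\end{proof}

\section{Uniqueness of tame solutions}

In this section we complete the proof of Theorem~\ref{Thm_Main}.
Constants may now depend on the solution.

\begin{prop}\label{Prop_Tame}
Let $\Phi$ be a tame solution.
There is a $b<b_0$ such that $\partial_\ell\bar u\ge b$ and
\[
  \int\fe=b_0-b .
\]
As $\rho\to\infty$, we have $|\rd\Phi|\lesssim\ell/\rho$ and $u=b\ell+o(\ell)$.
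If $b>0$, then $|Y-8Jz|\le\rho^{b+o(1)}$.
\end{prop}

\begin{proof}
By \eqref{Eq_Harmonic}, $\partial_\ell^2\bar u=-\rho^2\bar\fe$; hence, $\bar u$ is a concave function of $\ell$.
Since $u-U$ is locally bounded, its slope tends to $b_0$ as $\ell\to-\infty$.
Since $\Phi$ is tame, its slope has a finite limit $b$ as $\ell\to\infty$.
This gives the formula for $\int\fe$.
We have $b<b_0$ because $Y$ is not constant.

For large $\rho$ the function $f:=u+(k+1)\ell$ is positive and superharmonic, and $\bar f\lesssim\ell$.
Let $x\in\R^3$ with $R:=\rho(x)$ large, and set $B:=B_{R/4}(x)$.
By periodicity and rotational symmetry,
\[
  \fint_Bf\lesssim\log R\quad\text{and}\quad\fint_B\fe\lesssim R^{-2}.
\]
Testing $\Delta f\le0$ against $f^{-1}$ times the square of a cut-off function supported in $B_{R/2}(x)$ gives $\fint_Bf^{-2}|\nabla f|^2\lesssim R^{-2}$.
By H\"older's inequality,
\[
  \fint_B|\nabla f|^{2/3}\le\Big(\fint_Bf^{-2}|\nabla f|^2\Big)^{1/3}\Big(\fint_Bf\Big)^{2/3}\lesssim\Big(\frac{\log R}R\Big)^{2/3}.
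\]
Therefore, $\fint_B|\rd\Phi|^{2/3}$ satisfies the same bound.
Since $|\rd\Phi|^2$ is subharmonic, the mean value inequality \cite[Theorem 9.20]{GT} with exponent $1/3$ yields $|\rd\Phi|(x)\lesssim R^{-1}\log R$.

In particular, $u-\bar u\to0$, so that $u=b\ell+o(\ell)$.
Moreover, $|\nabla Y|\le\rho^{b-1+o(1)}$.
Integrating this gives the last assertion.
\end{proof}

A tame solution with $b>0$ cannot take values in a geodesic.
Indeed, $\Phi$ tends to the ideal point $(0,y_j)$ along $A_j$, and at least two of the $y_j$ are distinct.
The geodesic would have to join two of these points, and then $X$ would be bounded.
We use this observation in the next two proofs.

\begin{prop}\label{Prop_Unique}
Two tame solutions with the same exponent $b>0$ agree.
\end{prop}

\begin{proof}
Their distance $d$ is locally bounded on $W$ and subharmonic on $W\setminus\Gamma$.
Since $\Gamma$ is polar, $d$ extends to a subharmonic function on $W$.
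By Proposition~\ref{Prop_Tame} and \eqref{Eq_Distance}, $d=o(\ell)$.
Comparison with $\epsilon\ell$ on $\{\rho\ge1\}$, for all $\epsilon>0$, shows that $d$ attains its supremum in $\{\rho\le1\}$.
Hence, $d$ is constant.
By Proposition~\ref{Prop_Facts}(1) and the observation above, it vanishes.
\end{proof}

\begin{prop}
Let $\Phi$ be a tame solution.
If $J\ne0$, then $b\ge1$.
If $J=0$ and $b>0$, then $b>4\alpha-b_0$.
\end{prop}

\begin{proof}
The first assertion follows from $8|J|\le\int_0^1|Y_z|\,\rd z\le\rho^{b-1+o(1)}$.

For the second, let $y$ attain the maximum in the definition of $\alpha$, and set
\[
  \beta:=\log\frac{X^2+(Y-y)^2}X .
\]
This is the composition of $\Phi$ with a Busemann function $B$.
The Hessian of $B$ is the hyperbolic metric minus $\rd B\otimes\rd B$.
Therefore $\beta$ is subharmonic, and it is harmonic only if $\Phi$ takes values in a geodesic ending at $(0,y)$.
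It follows that $\bar\beta$ is a convex function of $\ell$ which is not affine.

Near $\bar A_j$, the function $\beta-U$ is bounded if $y_j=y$, and $\beta+U$ is bounded otherwise.
Consequently, the slope of $\bar\beta$ at $-\infty$ is
\[
  2\alpha-2(1-h-\alpha)=4\alpha-b_0 .
\]
By Proposition~\ref{Prop_Tame}, its slope at $+\infty$ is $b$.
\end{proof}

Together with Section~\ref{Sec_Exhaustion}, these propositions prove Theorem~\ref{Thm_Main}.

\section{From harmonic maps to spacetimes}

Let $\Phi=\Phi_b$ be one of the solutions constructed in Section~\ref{Sec_Exhaustion}.
Define $\Omega$ and $\gamma$ by \eqref{Eq_Quadrature}; each is determined up to an additive constant.

\subsection{The end}

\begin{prop}\label{Prop_End}
The functions $\Omega$ and $\gamma$ are periodic, and $e^\gamma X^{-1/2}\ge\rho^{-1/4-o(1)}$ as $\rho\to\infty$.
In particular, the hypersurfaces $\{t=\mathrm{const}\}$ are complete at infinity.
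\end{prop}

\begin{proof}
By \eqref{Eq_APriori},
\[
  \int_{\rho\ge3}|\Phi_z|^2\le c\quad\text{and}\quad\int_{3\le\rho\le R}|\Phi_\rho|^2\lesssim\log R .
\]
The periods $P_\Omega$ and $P_\gamma$ of $\rd\Omega$ and $\rd\gamma$ around a slice do not depend on $\rho$.
Integrating them over $\rho\in[3,R]$ gives
\[
  (R-3)|P_\Omega|\le\Big(\int\fe\Big)^{1/2}\Big(\int_{3\le\rho\le R}X^{-2}\Big)^{1/2}=o(R)
  \quad\text{and}\quad(R-3)|P_\gamma|\lesssim\sqrt{\log R}.
\]
Hence, both periods vanish.

By Proposition~\ref{Prop_Tame},
\[
  4\,\partial_\ell\bar\gamma\ge b^2-\rho^2\,\overline{|\Phi_z|^2}\quad\text{and}\quad|\gamma_z|\lesssim\ell^2/\rho .
\]
Therefore, $\gamma\ge b^2\ell/4-c$ for large $\rho$.
The assertion follows since $b^2/4-b/2\ge-1/4$.
\end{proof}

\subsection{The axis and the horizons}

The local regularity theory for Definition~\ref{Def_Solution} goes back to Weinstein \cite{W90,W92} and Li and Tian \cite{LT92}.
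We need it in the following form, for which we give a short proof in Appendix~\ref{Sec_Regularity}.

\begin{prop}\label{Prop_Regularity}
Let $\Phi$ be a solution.
Near a point of $A_j$, the functions $u-2\log\rho$ and $(Y-y_j)/\rho^4$ are smooth functions of $(\rho^2,z)$.
Near an end point of $A_j$, the functions $u-2\log r_2$ and $(Y-y_j)/r_2^4$ are smooth functions of $(r_1^2,r_2^2)$.
Their derivatives are controlled by the local bounds in Definition~\ref{Def_Solution}.
\end{prop}

The functions $r_1^2$ and $r_2^2$ are Lipschitz in $(\rho,z)$.
Hence, $u-U$ is locally Lipschitz on $W$, and $\fe$ is locally bounded.

Near $A_j$ write $u=2\log\rho+\tilde u$.
Proposition~\ref{Prop_Regularity} and \eqref{Eq_Quadrature} show that $\Omega$ and $\gamma-\log\rho-\tilde u$ are smooth functions of $(\rho^2,z)$, and that the latter is constant on $A_j$.
We denote this constant by
\[
  \theta_j:=\lim_{\rho\to0}(\gamma-u+\log\rho).
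\]
The cone angle of $g$ along $A_j$ is $2\pi e^{-\theta_j}$.
By Proposition~\ref{Prop_End}, $\theta_{j+N}=\theta_j$.

Near an interior point of $H_j$, the functions $X$, $\Omega$ and $\gamma$ are smooth in $(\rho^2,z)$.
By \eqref{Eq_Quadrature}, $\Omega$ and $e^{-\gamma}$ are constant on the interior of $H_j$.
We denote their values by $\Omega_j$ and $\kappa_j$.

\begin{prop}\label{Prop_Defect}
With $v:=u-U_j$, we have $\theta_j-\theta_{j-1}=v(p_j)-v(q_j)$.
\end{prop}

\begin{proof}
Let $\gamma_j$ be the function which \eqref{Eq_Quadrature} associates with the Schwarzschild solution $(e^{U_j},0)$, and set $\delta:=\gamma-\gamma_j$.
Then
\begin{align*}
  \delta_\rho&=\frac\rho4\Big(2\partial_\rho U_j\,v_\rho-2\partial_zU_j\,v_z+v_\rho^2-v_z^2+\frac{Y_\rho^2-Y_z^2}{X^2}\Big),\\
  \delta_z&=\frac\rho2\Big(\partial_\rho U_j\,v_z+\partial_zU_j\,v_\rho+v_\rho v_z+\frac{Y_\rho Y_z}{X^2}\Big).
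\end{align*}
Near $H_j$, the quantities $\rho|\nabla U_j|$, $|\nabla v|$ and $\fe$ are bounded.
Hence, $\delta$ is Lipschitz up to $\rho=0$, including at the poles.
On the interior of $H_j$ we have $\delta_z=0$, so $\delta(p_j)=\delta(q_j)$.

The Schwarzschild solution has the same cone angle on both sides of its horizon.
Therefore, $\theta_j-\theta_{j-1}=(\delta-v)(q_j)-(\delta-v)(p_j)$.
\end{proof}

\begin{prop}\label{Prop_Smooth}
If $\theta_j=0$ for all $j$, then \eqref{Eq_Metric} is a regular periodic spacetime.
\end{prop}

\begin{proof}
Near $A_j$ we have $e^{2\gamma}/X=e^{\tilde u}(1+\rho^2f)$ with $f$ smooth in $(\rho^2,z)$.
Hence, $g$ is smooth in the coordinates $(t,\rho\cos\phi,\rho\sin\phi,z)$.
Set $\phi':=\phi-\Omega_jt$.
Near an interior point of $H_j$, $g$ is smooth in the coordinates $(\rho\cosh\kappa_jt,\rho\sinh\kappa_jt,\phi',z)$.
By Proposition~\ref{Prop_End}, it remains to consider a pole of $H_j$.

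There, write $X=r_2^2e^{\tilde u}$ and $e^{2\lambda}:=4(r_1^2+r_2^2)e^{2\gamma}/X$, so that
\[
  g=-4r_1^2e^{-\tilde u}\rd t^2+r_2^2e^{\tilde u}(\rd\phi-\Omega\,\rd t)^2+e^{2\lambda}(\rd r_1^2+\rd r_2^2).
\]
We extend all the coefficients evenly in $r_1$ and $r_2$.
The change of coordinates \eqref{Eq_Pole} is conformal.
Hence, \eqref{Eq_Quadrature} and Proposition~\ref{Prop_Regularity} show that $\Omega$ is a smooth function of $(r_1^2,r_2^2)$.

By the above, $\lambda$ is smooth away from the origin.
It is bounded near the origin, because this holds for the Schwarzschild solution and the difference is $\delta-v/2$.
Denote the flat operators in $(r_1,r_2)$ by $\Delta_0$ and $\nabla_0$.
By \eqref{Eq_Gamma},
\[
  \Delta_0\lambda=-\frac{\partial_{r_2}\tilde u}{r_2}-\frac14|\nabla_0\tilde u|^2-\frac{|\nabla_0Y|^2}{4X^2}-\frac12\Delta_0\tilde u .
\]
The right-hand side is smooth.
Therefore, the singularity of $\lambda$ is removable, and $\lambda$ is a smooth function of $(r_1^2,r_2^2)$.

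On $\{r_1=0\}$ we have $\Omega=\Omega_j$ and $4e^{-\tilde u}=\kappa_j^2e^{2\lambda}$.
On $\{r_2=0\}$ we have $e^{\tilde u}=e^{2\lambda}$.
It follows that
\[
  g-e^{2\lambda}\big(\rd r_1^2-\kappa_j^2r_1^2\rd t^2+\rd r_2^2+r_2^2\rd\phi'^2\big)
\]
is a quadratic form in $r_1^2\rd t$ and $r_2^2\rd\phi'$ whose coefficients are smooth in $(r_1^2,r_2^2)$.
Consequently, $g$ extends smoothly in the coordinates
\[
  (r_1\cosh\kappa_jt,\ r_1\sinh\kappa_jt,\ r_2\cos\phi',\ r_2\sin\phi').
\]
The bifurcation surface lies over $H_j$ and is a sphere.
The surface gravity of $\partial_t+\Omega_j\partial_\phi$ is $\kappa_j>0$.
\end{proof}

\subsection{Angular velocities}

\begin{prop}\label{Prop_Smarr}
If $J\ne0$, then $\Omega$ has a limit at infinity.
If this limit is normalised to be zero, then
\[
  8\sum_{j=1}^NJ_j\Omega_j=b_0-b .
\]
\end{prop}

\begin{proof}
Since $X\gtrsim\rho\ell$ for $\rho\ge3$, we have $\int_{\rho\ge3}X^{-2}<\infty$.
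Together with $\int\fe<\infty$ this shows that $\bar\Omega$ converges.
On a slice, the oscillation of $\Omega$ is $O(\rho X_\infty^{-1}\bar\fe^{1/2})$, which tends to zero, and $\int_0^1|Y_z|\,\rd z\lesssim X_\infty\bar\fe^{1/2}$.
Hence, $\int_0^1\Omega Y_z\,\rd z=8J\bar\Omega+O(\rho\bar\fe)$ tends to zero.
Now apply Stokes' theorem to
\[
  \rd(\Omega\,\rd Y)=-\fe\,\rho\,\rd\rho\wedge\rd z
\]
and use Proposition~\ref{Prop_Tame}.
On $\rho=0$ only the horizon rods contribute.
\end{proof}

\section{Balancing the horizons}

By Proposition~\ref{Prop_Smooth}, and since a constant can be added to $\gamma$, it suffices to arrange that $\theta_1=\cdots=\theta_N$.

\begin{proof}[Proof of Theorem~\ref{Thm_Balance}]
Fix the $h_j$, the $J_j$ and $b$.
We regard the differences $\theta_j-\theta_{j-1}$ as functions on the open simplex
\[
  \Sigma:=\Big\{a\in(0,\infty)^N:\sum_ja_j=1-h\Big\}.
\]

\setcounter{step}{0}
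\begin{step}\label{Step_Bounded}
With $c$ independent of $a\in\Sigma$, we have
\[
  |(\theta_j-\log a_j)-(\theta_{j-1}-\log a_{j-1})|\le c .
\]
\end{step}

Write $v=(u-U)+(U-U_j)$ in Proposition~\ref{Prop_Defect}.
For $\rho\le2$ we have $|u-U|\le d(\Phi,\Phi_0)$, and this is bounded independently of $a$ by Proposition~\ref{Prop_APriori}.
By \eqref{Eq_U},
\[
  (U-U_j)(p_j)-(U-U_j)(q_j)=\sum_{k\ne j}\int_{H_k}\Big(\frac1{|p_j-\zeta|}-\frac1{|q_j-\zeta|}\Big)\rd\zeta .
\]
The rod $H_{j-1}$ contributes $-\log a_{j-1}+O(1)$, and $H_{j+1}$ contributes $\log a_j+O(1)$.
All the other rods have distance at least $\min_kh_k$ from $H_j$, and their total contribution is $O(1)$.

\begin{step}
The differences $\theta_j-\theta_{j-1}$ are continuous on $\Sigma$.
\end{step}

Suppose that $a^{(n)}\to a$ in $\Sigma$.
The model maps converge away from $\Gamma$.
By the uniform bound in Proposition~\ref{Prop_APriori}, every subsequence of the solutions $\Phi^{(n)}$ has a further subsequence which converges away from $\Gamma$.
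The limit is at bounded distance from the model map for $a$.
By Proposition~\ref{Prop_Unique}, it is the solution for $a$ with exponent $b$.

By Proposition~\ref{Prop_Regularity}, the functions $u^{(n)}-U^{(n)}$ are uniformly Lipschitz on $\{\rho\le1\}$.
Hence they converge uniformly there, and so do their values at the poles.
The assertion follows from Proposition~\ref{Prop_Defect}.

\begin{step}
There is an $a\in\Sigma$ with $\theta_1=\cdots=\theta_N$.
\end{step}

Define $F\colon\Sigma\to\Sigma$ by
\[
  F(a)_j:=(1-h)\frac{a_je^{-\theta_j}}{\sum_{k=1}^Na_ke^{-\theta_k}} .
\]
This depends only on the differences of the $\theta_j$ and is, therefore, continuous.
By Step~\ref{Step_Bounded}, the ratios $F(a)_j/F(a)_k$ are bounded.
Thus $F$ takes values in a compact convex subset of $\Sigma$.
By Brouwer's theorem it has a fixed point, and at a fixed point all the $\theta_j$ agree.
\end{proof}

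\begin{cor}\label{Cor_Counter}
Suppose that $N=2$, $h_1=h_2$, $a_1=a_2$ and $J_1=-J_2\ne0$.
For every $b\in(0,b_0)$, the solution $\Phi_b$ defines a regular periodic spacetime.
\end{cor}

\begin{proof}
The map $(X(\rho,z+\frac12),\,y_1-Y(\rho,z+\frac12))$ is a solution with the same exponent.
By Proposition~\ref{Prop_Unique} it equals $\Phi_b$.
Hence, $u$ and $\rd\gamma$ have period $1/2$.
Since $\gamma$ has period one, it has period $1/2$ as well.
Therefore, $\theta_1=\theta_2$.
\end{proof}

\appendix
\section{Regularity along the axis}\label{Sec_Regularity}

Equation \eqref{Eq_Harmonic} is a symmetry reduction of the Hermitian Yang--Mills equation; this observation is due to L.~Witten \cite{Wi}.
It brings the present problem close to the theory of periodic monopoles \cite{Mo}, although we do not use that theory.

A Hermitian metric $H$ on the trivial bundle over a domain in $\C^2\ni(\eta,\zeta)$ is \emph{Hermitian Yang--Mills (HYM)} if
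\[
  \partial_{\bar\eta}(H^{-1}\partial_\eta H)+\partial_{\bar\zeta}(H^{-1}\partial_\zeta H)=0 .
\]
We need two results about this equation.
First, by Donaldson \cite{Do}, the Dirichlet problem on a ball is solvable for arbitrary smooth boundary values, and $\tr(H^{-1}H')$ is subharmonic for any two HYM metrics $H$ and $H'$.
Second, by Bando and Siu \cite[Proposition 1]{BS}, a $C^0$ bound on a smooth HYM metric and its inverse implies interior bounds on all derivatives; a detailed proof is given in \cite[Appendix C]{JW}.

\begin{proof}[Proof of Proposition~\ref{Prop_Regularity}]
We can assume that $y_j=0$.
Near a point of $A_j$, set $\rho=|\zeta|$ and $z=\operatorname{Re}\eta$.
Near a pole, set $r_1=|\eta|$ and $r_2=|\zeta|$.
In either case $\Phi$ pulls back to a smooth map on $\bar B\setminus\{\zeta=0\}$, for a small ball $B\subset\C^2$ centred on $\{\zeta=0\}$.
Moreover, $X\asymp|\zeta|^2$ and $|Y|\lesssim X$.

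\setcounter{step}{0}
\begin{step}
The matrix
\[
  H:=\frac1X\begin{pmatrix}|\zeta|^{-2}(X^2+Y^2)&(\zeta/\bar\zeta)\,Y\\(\bar\zeta/\zeta)\,Y&|\zeta|^2\end{pmatrix}
\]
is a bounded HYM metric with determinant one on $\bar B\setminus\{\zeta=0\}$.
\end{step}

Set
\[
  P:=\frac1X\begin{pmatrix}X^2+Y^2&Y\\Y&1\end{pmatrix}.
\]
Equation \eqref{Eq_Harmonic} is equivalent to
\[
  \partial_\rho(\rho P^{-1}P_\rho)+\partial_z(\rho P^{-1}P_z)=0 .
\]
This form of the equation is invariant under conformal changes of the two coordinates.
In both sets of variables it is the HYM equation for $P$.
Finally, $H=G^*PG$ with the holomorphic matrix $G=\operatorname{diag}(\zeta^{-1},\zeta)$.

\begin{step}
The metric $H$ extends smoothly across $\{\zeta=0\}$.
\end{step}

Let $H_\epsilon$ be the HYM metric on $\bar B$ with boundary values $\exp(\chi(|\zeta|/\epsilon)\log H)$.
By the maximum principle, $\det H_\epsilon=1$ and $\tr H_\epsilon\le c$.

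The function $\tr(H^{-1}H_\epsilon)-2$ is non-negative, uniformly bounded, and subharmonic away from the polar set $\{\zeta=0\}$.
It vanishes on $\partial B\cap\{|\zeta|\ge\epsilon\}$.
Comparing it with the harmonic extension of its boundary values shows that $H_\epsilon\to H$ on $B\setminus\{\zeta=0\}$.
By the estimate of Bando and Siu, the convergence holds in $C^\infty_{\rm loc}(B)$.
The bounds depend only on $B$ and $\sup|H|$.

\begin{step}
We prove the proposition.
\end{step}

The entry $H_{22}=|\zeta|^2/X$ is smooth, positive, and invariant under rotations of $\zeta$.
By Whitney's theorem on even functions, it is a smooth function of $|\zeta|^2$ and the remaining variables.
The entry $H_{12}$ is smooth and has weight two under these rotations.
Hence, it is $\zeta^2$ times such a function; that is, $Y/(X|\zeta|^2)$ is smooth.
Near a pole both functions are also invariant under rotations of $\eta$, so they are smooth in $(|\eta|^2,|\zeta|^2)$.
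\end{proof}

\end{document}
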